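\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\tr}[2]{\mathrm{tr}_{#1}{#2}}
\newcommand{\ti}[1]{\tilde{#1}}
\newcommand{\ov}[1]{\overline{#1}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Blow-up for symplectic Calabi-Yau]{H\"older estimates and blow-up for the symplectic Calabi-Yau equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the Calabi-Yau equation on an arbitrary closed tamed almost-complex $4$-manifold, we prove a H\"older estimate and a diameter bound which use only an $L^p$ bound on the volume form. We deduce that the $C^\infty$ estimates conjectured by Donaldson cannot fail in codimension two: a nonempty blow-up set has positive capacity. We also show that, in contrast with K\"ahler surfaces, solutions can blow up along a real hypersurface when the volume forms converge smoothly to a semipositive limit.
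\end{abstract}

\maketitle

\section{Introduction}
By Yau's theorem \cite{Ya}, each K\"ahler class on a compact manifold contains exactly one metric with a given volume form of the correct total mass. Donaldson \cite{Do} observed that in real dimension four this problem remains elliptic when the complex structure is not integrable, and asked whether Yau's a priori estimates survive.

Let $(M^4,J)$ be a closed connected almost-complex manifold. A symplectic form $\omega$ \emph{tames} $J$ if its $(1,1)$-part $\omega^{(1,1)}$ is positive, and it is \emph{compatible} with $J$ if moreover $\omega=\omega^{(1,1)}$. Throughout the paper $\omega$ tames $J$, and $\ti\omega$ is compatible with $J$ and cohomologous to $\omega$. We write $g,\ti g$ for their Hermitian metrics and put $dV=(\omega^{(1,1)})^2$. The Calabi-Yau equation is
\begin{equation}\label{cy}
\ti\omega^2=\sigma=e^FdV.
\end{equation}

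\begin{conjecture}[Donaldson]\label{con}
Solutions of \eqref{cy} satisfy $C^\infty$ a priori bounds depending only on $(M,J)$, $\omega$ and $\sigma$.
\end{conjecture}

Weinkove \cite{We} proved this when $\omega$ is compatible and the Nijenhuis tensor is small, and Tosatti-Weinkove-Yau \cite{TWY} proved it under a curvature condition on $g$. In general, by \cite{TWY} it is enough to bound
$$\lambda=\tr{g}{\ti g}$$
from above. For this it suffices to have an integral bound for the almost-K\"ahler potential $\vp$, defined by $\Delta_{\ti g}\vp=2-\tr{\ti g}{g}$ and $\sup_M\vp=0$, see \cite{TWY,TW2,GP}. More recently Tosatti \cite{To2} proved that $\lambda\leq C(1+\sup_M|a|^2_{\ti g})$, where $a$ is the primitive of $\ti\omega-\omega$ of least $L^2(\ti g)$ norm. These general results reduce the conjecture to a bound on a quantity which is not controlled. One of the intended applications, that a tamed $J$ admits a compatible symplectic form, has now been obtained by other means \cite{OA}.

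There is also an expected picture of how the estimates could fail. Donaldson \cite[\S 5.2]{Do} suggested that solutions become singular along a null-homologous positive current, which a taming form forbids. Tosatti-Weinkove \cite[\S 5]{TW1} proposed to show that the blow-up set has real codimension at least two.

We do not settle Conjecture \ref{con}. We prove a zeroth order estimate with no assumption on $J$, we rule out blow-up in codimension two, and we show that the conjecture is false in the degenerate form which holds on K\"ahler surfaces. A constant is called \emph{uniform} if it is independent of $\ti\omega$, can be chosen the same for all $(J,\omega)$ in a $C^\infty$-compact set of tamed pairs, and depends on $F$ only as specified.

\begin{theorem}\label{holder}
Let $p>1$. There are uniform constants $C,\alpha>0$, depending on $p$ and on an upper bound for $\|e^F\|_{L^p(dV)}$, such that we can write
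\begin{equation}\label{dec}
\ti\omega=\omega-dd^cu+db,\qquad \|u\|_{C^\alpha(g)}+\|b\|_{C^\alpha(g)}\leq C,
\end{equation}
for a smooth function $u$ and a smooth $1$-form $b$. For all $g$-balls $B_r(x)$ and all $x,z\in M$ we have
\begin{equation}\label{morrey}
\int_{B_r(x)}\lambda\,dV\leq Cr^{2+2\alpha},\qquad \mathrm{dist}_{\ti g}(x,z)\leq C\,\mathrm{dist}_g(x,z)^\alpha,
\end{equation}
and for every smooth function $\chi$ we have
\begin{equation}\label{hardy}
\int_M\chi^2\lambda\,dV\leq C\int_M(|d\chi|^2_{\ti g}+\chi^2)\sigma.
\end{equation}
If $C$ is also allowed to depend on $\sup_M|F|$, then
\begin{equation}\label{sob}
\Big(\int_M|\chi|^{8/3}\sigma\Big)^{3/4}\leq C\int_M(|d\chi|^2_{\ti g}+\chi^2)\sigma.
\end{equation}
\end{theorem}

Next, let $(J_j,\omega_j,\sigma_j)$ converge smoothly to $(J,\omega,\sigma)$, where $\omega$ tames $J$ and $\sigma>0$, and let $\ti\omega_j$ be corresponding solutions of \eqref{cy}. The \emph{blow-up set} $Z$ is the compact set of points which have no neighborhood on which the functions $\lambda_j$ are bounded independently of $j$. Conjecture \ref{con} predicts that $Z=\emptyset$. Recall that $Z$ has \emph{zero capacity} if there are Lipschitz functions $0\leq\chi\leq1$, equal to $1$ near $Z$, with arbitrarily small $W^{1,2}(g)$ norm. This is the case if $Z$ has $\sigma$-finite $2$-dimensional Hausdorff measure \cite[\S 4.7]{EG}.

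\begin{theorem}\label{blow}
In this setting, suppose that one of the following holds:
\begin{itemize}
\item[(a)] $Z$ has zero capacity;
\item[(b)] there is $K$ with $\mathrm{Vol}_g\{\lambda_j>t\}\leq Kt^{-2}$ for all $j$ and all $t>0$.
\end{itemize}
Then $Z=\emptyset$, and the forms $\ti\omega_j$ are bounded in $C^k(M,g)$ for every $k$.
\end{theorem}

Our last result shows that larger blow-up sets do occur if the limiting volume form is allowed to vanish.

\begin{theorem}\label{ex}
For every $m>1$ there are a closed almost-K\"ahler $4$-manifold $(M,J,\omega)$, a closed real hypersurface $Y\subset M$, and $J$-compatible symplectic forms $\ti\omega_\ve\in[\omega]$, $0<\ve\leq 1$, such that as $\ve\to0$:
\begin{itemize}
\item[(a)] $\ti\omega_\ve^2\geq C^{-1}\ve\,\omega^2$, and $\ti\omega_\ve^2$ converges in $C^\infty(M)$;
\item[(b)] $\ti\omega_\ve$ converges locally smoothly on $M\setminus Y$, while $\lambda_\ve\geq C^{-1}\ve^{-(m-1)/2}$ on $Y$ and $\int_M\lambda_\ve^{m/(m-1)}dV\to\infty$;
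\item[(c)] the almost-K\"ahler potentials satisfy $\sup_M|\vp_\ve|\to\infty$.
\end{itemize}
\end{theorem}

Some comments on these results are in order.\\

\noindent 1. On K\"ahler manifolds, the H\"older estimate is due to Ko\l odziej \cite{Ko} and the distance estimate to Y. Li \cite{Li}; see also \cite{GPSS}. By \eqref{morrey}, the metrics $\ti g$ have bounded diameter and form a Gromov-Hausdorff precompact family. The proof also gives $\int_M|b-d^cu|^2_{\ti g}\sigma\leq C$, see \eqref{Eu}. Hence the $1$-form $a$ of \cite{To2} is uniformly bounded in $L^2(\ti g)$.\\

\noindent 2. By Theorem \ref{blow}, a nonempty blow-up set is never contained in a countable union of $J$-holomorphic curves. Here the assumption $[\ti\omega]=[\omega]$ is essential, since Ricci-flat K\"ahler metrics do blow up along curves when their class tends to the boundary of the K\"ahler cone \cite{To1}. The model for this is the flat metric of $\mathbb{C}^2/\pm1$ viewed on the minimal resolution, for which $\lambda$ lies locally in weak $L^2$ but not in $L^2$.\\

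\noindent 3. On a K\"ahler surface, $\sup_M|\vp|$ is bounded in terms of $\sup_Me^F$ \cite{Ya}, and $\sup_M\lambda$ is bounded in terms of $\|e^F\|_{C^2}$ \cite{Bl}. By Theorem \ref{ex}, both statements fail for non-integrable $J$, even if all derivatives of $e^F$ are bounded. So any proof of Conjecture \ref{con} has to use the lower bound for $\sigma$, already in order to bound $\vp$. The potential $u$ in \eqref{dec} does stay bounded in these examples.\\

\noindent 4. Potentials in which $dd^c$ is corrected by a nonlocal term were studied in \cite{TWZZ}. An existence theorem for the associated Monge-Amp\`ere equation, on a fixed almost-K\"ahler background, is asserted in the preprint \cite{WZZZ}. We do not use these works.\\

To prove Theorem \ref{holder} we average $\ti\omega$ with the exponential map of the Chern connection, an idea due to Demailly \cite{De} and used on almost-complex manifolds in \cite{Pa,TWZZ}. The Nijenhuis tensor produces a term which appears to be as large as the potential, and the main point is that it is much smaller because $\ti\omega$ is closed. For Theorem \ref{blow} we show that blow-up produces positive, almost $dd^c$-closed forms whose differentials are bounded in $W^{-1,2}$ but do not tend to zero. This step is modeled on the finite energy of harmonic currents, due to Forn\ae ss-Sibony \cite{FS}. The closest almost-complex result is the $L^2$ estimate of \cite{OA}, which concerns positive currents that become closed after adding a current of type $(2,0)+(0,2)$, a property which is not available here. The examples in Theorem \ref{ex} live on the Liouville domains of Geiges \cite{Ge} and Mitsumatsu \cite{Mi}.

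\section{Proof of Theorem \ref{holder}}
We write $\delta=\delta(x,z)$ for the $g$-distance, and fix a small uniform $r_0\leq e^{-1}$. Put
$$d\mu=\omega\wedge\ti\omega=\tfrac12\lambda\,dV=\tfrac12(\tr{\ti g}{g})\sigma,\qquad \nu(x,r)=r^{-2}\mu(B_r(x)).$$
The total mass of $\mu$ is $\int_M\omega^2$. For a real $1$-form $\xi$ let $\xi^c=-\frac12\xi\circ J$, and let $d^c\chi=(d\chi)^c$. Diagonalizing $\ti g$ with respect to $g$ gives
\begin{equation}\label{alg}
\xi\wedge\eta^c\wedge\ti\omega=\tfrac14\ti g(\xi,\eta)\sigma,\qquad |\xi|^2_{\ti g}\,\sigma\leq2|\xi|_g^2\,d\mu,\qquad|\xi|^2_g\leq\lambda|\xi|^2_{\ti g}.
\end{equation}
In particular $\Delta_{\ti g}\chi=2\,dd^c\chi\wedge\ti\omega/\sigma$ is half the Laplace-Beltrami operator.

For $x\in M$ and $0<r\leq r_0$ there is a smooth function $G$ on $M$ with
\begin{equation}\label{G}
\begin{gathered}
|G|\leq C(1+|\log\delta|),\qquad|dG|_g\leq C(\delta+r)^{-1},\\
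(dd^cG)^{(1,1)}\geq\big(C^{-1}r^{-2}\mathbf{1}_{B_r(x)}-C\big)\omega^{(1,1)},
\end{gathered}
\end{equation}
where $\delta=\delta(x,\cdot)$. This is a regularization of Chirka's function, see \cite{IR,OA}. To construct it, take coordinates $z$ centered at $x$ in which $J$ and $g$ are standard at the origin, let $R=(|z|^2+r^2)^{1/2}$, and multiply $\log R+AR$ by a fixed cutoff. The flat Levi forms of $\log R$ and $R$ are at least $C^{-1}r^2R^{-4}$ and $C^{-1}R^{-1}$ respectively. Passing to $J$ changes them by $O(R^{-1})$ and $O(1)$, so \eqref{G} holds for a large uniform $A$.

Since $\int_M dd^cG\wedge\ti\omega=0$, we obtain
\begin{equation}\label{lelong}
\nu(x,r)\leq C.
\end{equation}
Summing over dyadic annuli, $\int_M\delta^{-3/2}d\mu\leq C$ and $\int_M(\delta+r)^{-2}d\mu\leq C|\log r|$. Thus $\int_M|dG|^2_{\ti g}\sigma\leq C|\log r|$. Integrating $\chi\,dd^cG\wedge\ti\omega$ by parts, we see that every smooth $\chi\geq0$ satisfies
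\begin{equation}\label{cap}
\nu(x,r)\inf_{B_r(x)}\chi\leq C\sqrt{|\log r|\,\cE(\chi)},\qquad\cE(\chi):=\int_M\chi^2d\mu+\int_M|d\chi|^2_{\ti g}\sigma.
\end{equation}

We will apply \eqref{cap} to functions comparable to the Riesz potentials
$$U(x)=\int_M\frac{d\mu(z)}{\delta^2},\qquad U_{\gamma,r}(x)=\int_M\frac{d\mu(z)}{\delta^2(\delta^2+r^2)^{\gamma/2}}.$$
They are provided by the following result, whose constants do not depend on $F$.

\begin{proposition}\label{prop}
There are uniform $C>0$ and $0<\gamma_0\leq\frac12$ with the following properties.

{\rm (i)} We can write $\ti\omega=\omega-dd^cu+db$ with $u,b$ smooth and
$$u\geq1,\qquad C^{-1}U\leq u\leq CU,\qquad|b|_g\leq C.$$
If $\nu(x,r)\leq C'r^{2\alpha}$ for all $x,r$, where $0<\alpha\leq\frac14$, then $u$ and $b$ are bounded in $C^\alpha$ in terms of $C'$ and $\alpha$.

{\rm (ii)} For $0<\gamma\leq\gamma_0$ and $0<r\leq r_0$ there are a smooth function $W\geq1$ and a smooth $1$-form $\beta$ with
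$$C^{-1}U_{\gamma,r}\leq W\leq C(U_{\gamma,r}+\gamma^{-1}),\qquad|\beta|_g\leq C\gamma W,$$
\begin{equation}\label{Wineq}
(dd^cW+d\beta)^{(1,1)}\geq-r^{-\gamma}\ti\omega-C\gamma W\omega^{(1,1)}.
\end{equation}
\end{proposition}

\noindent {\bf Proof of Theorem \ref{holder} assuming Proposition \ref{prop}.}
Let $H=\sup_Mu$. The main task is to bound $H$. The function $\Psi(x)=2+\int_M\delta^{-3}d\mu(z)$ is bounded in $L^1(dV)$. Splitting the integrals at $\delta=1/\Psi(x)$ and using \eqref{lelong} gives
\begin{equation}\label{hed}
U\leq C\log\Psi,\qquad U_{\gamma,r}\leq C\Psi^\gamma\log\Psi.
\end{equation}
By H\"older's inequality, for a small uniform $A_0>0$, and after decreasing $\gamma_0$,
\begin{equation}\label{int}
\int_Me^{A_0u}\sigma\leq C,\qquad\int_MW^2\sigma\leq C\gamma^{-2}.
\end{equation}
This is the only place where the $L^p$ bound for $e^F$ is used.

Let $0<A\leq A_0$ and let $\chi$ be smooth. We wedge the identity in (i) with $\chi^2e^{Au}\ti\omega$ and integrate by parts:
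$$\int_M\chi^2e^{Au}\sigma=\int_M\chi^2e^{Au}d\mu+\int_Me^{Au}(2\chi\,d\chi+A\chi^2du)\wedge(d^cu-b)\wedge\ti\omega.$$
Put $Q_1=\int\chi^2e^{Au}d\mu$, $Q_2=\int\chi^2|du|^2_{\ti g}e^{Au}\sigma$ and $Q_3=\int|d\chi|^2_{\ti g}e^{Au}\sigma$. By \eqref{alg} and $|b|_g\leq C$,
$$Q_1+\tfrac A4Q_2\leq\int_M\chi^2e^{Au}\sigma+\tfrac12\sqrt{Q_2Q_3}+C\sqrt{Q_1Q_3}+CA\sqrt{Q_1Q_2}.$$
After decreasing $A_0$, Young's inequality gives
$$Q_1+AQ_2\leq CA^{-1}Q_3+C\int_M\chi^2e^{Au}\sigma.$$
Taking $\chi=1$ and $A=A_0$, we get from \eqref{int} that
\begin{equation}\label{Eu}
\cE(u)\leq C.
\end{equation}
Taking instead $A=A_0/H$, we get for all $\chi$
\begin{equation}\label{hardyH}
\int_M\chi^2d\mu\leq CH\int_M|d\chi|^2_{\ti g}\sigma+C\int_M\chi^2\sigma.
\end{equation}

We now estimate $\nu$ in two ways. Fix $x$, let $t_0=|\log r_0|$, and put
$$\Phi(t)=\int_{t_0}^t\nu(x,e^{-s})\,ds.$$
By Fubini's theorem $U(x)\leq2\Phi(\infty)+C$. Similarly, if $r=e^{-t}$ and $x'\in B_r(x)$, then
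$$\Phi(t)\leq\frac12\int_M\frac{d\mu(z)}{\max(r,\delta(x,z))^2}\leq2U(x')\leq Cu(x').$$
So \eqref{cap} and \eqref{Eu} give $\Phi\Phi'\leq C\sqrt t$, and therefore
\begin{equation}\label{first}
\Phi(t)\leq Ct^{3/4}.
\end{equation}

For the second estimate we wedge \eqref{Wineq} with $W\ti\omega$ and integrate by parts. Since $|\beta|_g\leq C\gamma W$ and $W\geq1$, this gives
$$\int_M|dW|^2_{\ti g}\sigma\leq C\gamma\int_MW^2d\mu+Cr^{-\gamma}\int_MW^2\sigma.$$
Choose $\gamma=c/H$ with $c>0$ small and uniform. Then \eqref{hardyH} allows us to absorb the first term on the right, and \eqref{int} gives $\int_M|dW|^2_{\ti g}\sigma\leq CH^2r^{-\gamma}$. Using \eqref{hardyH} again, $\cE(W)\leq CH^3r^{-\gamma}$. On $B_r(x)$ we have $W\geq C^{-1}r^{-\gamma}\nu(x,r)$, so \eqref{cap} yields
\begin{equation}\label{second}
\nu(x,r)^4\leq CH^3r^{c/H}|\log r|.
\end{equation}

Now let $x$ be a maximum point of $u$. We may assume that $H^{7/6}\geq t_0$. We use \eqref{first} up to $t=H^{7/6}$ and \eqref{second} afterwards:
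$$H\leq C+C\Phi(\infty)\leq C+CH^{7/8}+CH^2\int_{H^{1/6}}^\infty s^{1/4}e^{-cs/4}ds\leq C+CH^{7/8}.$$
Hence $H\leq C$.

Now \eqref{hardyH} is \eqref{hardy}, and \eqref{second} gives the first inequality in \eqref{morrey} for a small uniform $\alpha$. Then \eqref{dec} follows from (i). The Lipschitz function $\psi=\mathrm{dist}_{\ti g}(x,\cdot)$ satisfies $|d\psi|_g^2\leq\lambda$ almost everywhere, so $\int_{B_r}|d\psi|_gdV\leq Cr^{3+\alpha}$ on every ball. Morrey's lemma \cite[Theorem 7.19]{GT} gives the second inequality in \eqref{morrey}. Finally, the $L^1$ Sobolev inequality for $g$ and \eqref{alg} give
$$\|\chi^2\|_{L^{4/3}(dV)}\leq C\int_M(|\chi||d\chi|_g+\chi^2)dV\leq C\int_M(\lambda\chi^2+|d\chi|^2_{\ti g}+\chi^2)dV.$$
When $F$ is bounded, this and \eqref{hardy} imply \eqref{sob}.\\

\noindent {\bf Beginning of proof of Proposition \ref{prop}.}
Let $\nabla$ be the Chern connection of $g$, see \cite[\S 2]{TWY}. It preserves $g$ and $J$, and its torsion $\cT$ has no $(1,1)$-part, that is
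\begin{equation}\label{tors}
\cT(JX,X')=\cT(X,JX'),\quad\text{and so}\quad\cT(X,JX)=0.
\end{equation}
Let $E:TM\to M$ be its exponential map. We denote points of $T_xM$ by $y$, put $\rho=|y|_g$, and work where $\rho\leq r_0$. There $E|_{T_xM}$ is a diffeomorphism onto its image, with uniformly bounded distortion. Vertical tangent vectors to $TM$ are identified with elements of $T_xM$, and $X^h$ is the horizontal lift of $X$. In particular $y$ and $Jy$ are vector fields on $TM$. They commute with each other and with all horizontal lifts.

Let $P$ be parallel transport along the geodesic $c(t)=E(ty)$, $0\leq t\leq1$. Then $dE(X^h+X')=\xi(1)$, where $(\xi,\eta)$ solves the Jacobi system
$$\nabla_t\xi=\cT(\dot c,\xi)+\eta,\qquad\nabla_t\eta=\mathcal{R}(\dot c,\xi)\dot c,\qquad(\xi,\eta)(0)=(X,X'),$$
and $\mathcal R$ is the curvature. So $dE(y)=Py$, and for unit vectors $X,X'$
$$dE(X')=P\big(X'+\tfrac12\cT(y,X')\big)+O(\rho^2),\quad dE(X^h)=P\big(X+\cT(y,X)\big)+O(\rho^2).$$
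Together with \eqref{tors} this gives
\begin{equation}\label{jac}
dE(Jy)=JPy+O(\rho^3),\qquad dE((JX)^h)=J\,dE(X^h)+PL_Xy+O(\rho^2),
\end{equation}
where $L_Xy=\cT(y,JX)-J\cT(y,X)$. Again by \eqref{tors}, $L_X$ is \emph{antilinear}: $L_XJ=-JL_X$.

Let $dm$ be the measure on $T_xM$ given in polar coordinates by $d\rho/\rho$ times the round probability measure; it is a constant multiple of $\rho^{-4}dy$. Let $\kappa=\kappa(\rho)\geq0$ be smooth, nonincreasing and supported in $[0,r_0)$, and put $k(\rho)=\int_\rho^\infty\kappa(s)\,ds/s$. Integrals with respect to $dm$ are always over one fiber $T_xM$.\\

\noindent {\bf The main claim.}
For use in the next section we state the claim for any smooth positive $(1,1)$-form $S$, closed or not. Let $T=E^*S$ and $\ell=(\tr gS)\circ E$, and put
$$\cM(x)=\int\Big((|\rho\kappa'|+\rho\kappa)\rho^2\ell+\kappa\rho^3\,|dS|_g\circ E\Big)dm.$$
We claim that for endomorphisms $L$ of $T_xM$ with $|L|\leq1$, and with $C$ independent of $S$ and $\kappa$,
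\begin{align}
\Big|\int\kappa\,T(y,Ly)\,dm\Big|&\leq C\cM\quad\text{if $L$ is skew or antilinear},\label{c1}\\
\Big|\int\kappa\,g(y,Ly)\,\ell\,dm\Big|&\leq C\cM\quad\text{if $L$ is antilinear},\label{c2}\\
\Big|\int\big(2k\,T(y,Jy)-\kappa\rho^2\ell\big)dm\Big|&\leq C\cM\quad\text{if }dS=0.\label{c3}
\end{align}

\noindent {\bf End of proof of Proposition \ref{prop} assuming the main claim.}
Take $S=\ti\omega$, so that $dT=0$. Define a function and a $1$-form on $M$ by
$$w=2\int k\,T(y,Jy)\,dm,\qquad a_\kappa(X)=\int\kappa\,T(y,X^h)\,dm.$$
They are smooth, because $T(y,Jy)$ and $T(y,X^h)$ are smooth and vanish at $y=0$. The flows of $X^h$ and $Jy$ preserve $\rho$ and $dm$. We integrate the identity
$$0=dT(X^h,y,Jy)=X^h\big(T(y,Jy)\big)+y\big(T(Jy,X^h)\big)+Jy\big(T(X^h,y)\big)$$
against $k\,dm$, and use $\rho k'=-\kappa$, to get $dw(X)=-2\int\kappa\,T(Jy,X^h)dm$. Thus $\beta:=a_\kappa-d^cw$ is given by
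\begin{equation}\label{beta}
\beta(X)=\int\kappa\,\big(T(y,X^h)-T(Jy,(JX)^h)\big)dm.
\end{equation}
Let $X$ be a unit vector. Since $\ti\omega$ is $J$-invariant, \eqref{jac} shows that the expression in parentheses is $T(y,JL_Xy)+O(\rho^3\ell)$. As $JL_X$ is antilinear, \eqref{c1} gives
\begin{equation}\label{betabd}
|\beta|_g\leq C\cM.
\end{equation}

Next we compute $da_\kappa$. We have $[X_1^h,X_2^h]=[X_1,X_2]^h-\mathcal{R}(X_1,X_2)y$, and by Cartan's formula $(d\iota_yT)(X_1^h,X_2^h)=y\big(T(X_1^h,X_2^h)\big)$. Integrating by parts in $\rho$, with a boundary term at $\rho=0$, we find
\begin{equation}\label{hom}
dd^cw+d\beta=da_\kappa=\Theta-\kappa(0)\ti\omega,
\end{equation}
$$\Theta(X_1,X_2)=\int|\rho\kappa'|\,T(X_1^h,X_2^h)\,dm-\int\kappa\,T(y,\mathcal{R}(X_1,X_2)y)\,dm.$$
The curvature is skew, so the last integral is $O(\cM)$ by \eqref{c1}. For a unit vector $X$, write $dE(X^h)=\xi$ and $dE((JX)^h)=J\xi+e$, where $|e|_g\leq C\rho$ by \eqref{jac}. Then
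$$T(X^h,(JX)^h)\geq|\xi|^2_{\ti g}-|\xi|_{\ti g}|e|_{\ti g}\geq-\tfrac14|e|^2_{\ti g}\geq-C\rho^2\ell.$$
Therefore
\begin{equation}\label{Theta}
\Theta^{(1,1)}\geq-C\cM\,\omega^{(1,1)}.
\end{equation}

Fix a nonincreasing cutoff $\zeta$, equal to $1$ on $[0,r_0/2]$ and supported in $[0,r_0)$. For $0\leq\gamma\leq\frac12$ take $\kappa=\zeta(\rho)(\rho^2+r^2)^{-\gamma/2}$, and put $\hat U=\int\kappa\rho^2\ell\,dm$. Then
$$C^{-1}U_{\gamma,r}-C\leq\hat U\leq CU_{\gamma,r}.$$
We have $|\rho\kappa'|\leq\gamma\kappa+C|\zeta'|$ and $\int\kappa\rho^3\ell\,dm\leq C\int_M\delta^{-3/2}d\mu\leq C$. Hence
$$\cM\leq\gamma\hat U+C.$$
If $\gamma\leq\gamma_0$ with $\gamma_0$ small, then \eqref{c3} gives $\frac12\hat U-C_1\leq w\leq2\hat U+C_1$ for a uniform $C_1$.

For $\gamma>0$ let $W=w+(C_1+1)/\gamma$. Then $W\geq\frac12\hat U+\gamma^{-1}$, so $\cM\leq C\gamma W$. Part (ii) follows from \eqref{betabd}, \eqref{hom} and \eqref{Theta}.

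For $\gamma=0$ we have $\kappa(0)=1$ and $\cM\leq C$. Also $|\Theta|_g\leq C$, because $\kappa'$ is supported in $\rho\geq r_0/2$. By \eqref{hom}, $\Theta$ is closed and cohomologous to $\ti\omega$, and hence to $\omega$. Hodge theory and the elliptic $L^q$ estimates give a smooth $1$-form $\beta'$ with $d\beta'=\Theta-\omega$ and $\|\beta'\|_{C^{1/2}}\leq C$. Set $u=w+C_1+1$ and $b=\beta'-\beta$. Since $U\geq C^{-1}$, this proves the first assertion of (i).

For the second assertion, change variables to $z=E(y)$ in the definition of $w$ and in \eqref{beta}. In both cases $\ti\omega(z)$ is evaluated on a bivector which is smooth in $(x,y)$ and vanishes to second order at $y=0$. For \eqref{beta} this follows from \eqref{jac}, after writing $T(Jy,(JX)^h)=\ti\omega(J\,dE(Jy),J\,dE((JX)^h))$. So $w$ and $\beta$ have the form $\int_M\mathcal K(x,z)\cdot\ti\omega(z)\,dV(z)$, with $|\mathcal K|\leq C\delta^{-2-\alpha}$ and $|\nabla_x\mathcal K|\leq C\delta^{-3-\alpha}$; the factor $\delta^{-\alpha}$ accounts for the logarithm in $k$. Given $x,x'$ at distance $r$, we split the integral into $B_{2r}(x)$ and its complement. If $\mu(B_s)\leq C's^{2+2\alpha}$ for all balls, each part contributes $O(r^\alpha)$ to the difference of the values at $x$ and $x'$. This proves (i).\\

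\noindent {\bf Proof of the main claim.}
We work in one fiber $T_xM$. Let $D_1,D_2$ be endomorphisms, with $D_1$ skew. The vector fields $D_1y$ and $D_2y$ commute with $y$, and their bracket is $(D_2D_1-D_1D_2)y$. Hence
\[\begin{split}
dT(y,D_1y,D_2y)={}&y\big(T(D_1y,D_2y)\big)-D_1y\big(T(y,D_2y)\big)\\
&+D_2y\big(T(y,D_1y)\big)+T(y,(D_2D_1-D_1D_2)y).
\end{split}\]
We integrate against $\kappa\,dm$, which is preserved by $D_1y$. There is no boundary term at the origin, because the functions being differentiated are $O(\rho^2)$. We get
\begin{equation}\label{star}
\begin{split}
\int\kappa\,T(y,(D_2D_1-D_1D_2)y)\,dm=\int\Big(&\kappa\,dT(y,D_1y,D_2y)+\rho\kappa'\,T(D_1y,D_2y)\\
&+T(y,D_1y)\,\mathrm{div}_m(\kappa D_2y)\Big)dm.
\end{split}
\end{equation}
For bounded $D_1,D_2$, the first two terms on the right contribute $O(\cM)$. The third vanishes if $D_2$ is skew. Since $\mathfrak{so}(4)$ is spanned by commutators, \eqref{c1} holds for skew $L$.

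In particular it holds for $L=J$. By \eqref{jac} and the positivity of $S$ we have $T(y,Jy)\geq-C\rho^3\ell$, and so
\begin{equation}\label{abs}
\int\kappa\,|T(y,Jy)|\,dm\leq C\cM.
\end{equation}
If $L$ is antilinear, take $D_1=J$ and $D_2=\frac12JL$, so that $D_2D_1-D_1D_2=L$. Since $|\mathrm{div}_m(\kappa D_2y)|\leq C(\kappa+|\rho\kappa'|)$, the third term in \eqref{star} contributes $O(\cM)$ by \eqref{abs}. This proves \eqref{c1}.

Now choose a skew $I$ with $I^2=-1$ and $IJ=-JI$, and let $K=JI$. The vectors $y,Jy,Iy,Ky$ are orthogonal and have length $\rho$, so
\begin{equation}\label{trace}
T(y,Jy)+T(Iy,Ky)=\rho^2\ell+O(\rho^3\ell).
\end{equation}
Suppose that $dS=0$, and apply \eqref{star} with $D_1=I$, $D_2=K$, and $k$ in place of $\kappa$. Since $KI-IK=-2J$, we get $2\int k\,T(y,Jy)dm=\int\kappa\,T(Iy,Ky)dm$. Then \eqref{c3} follows from \eqref{trace} and \eqref{abs}.

Finally, let $L$ be symmetric and antilinear. The bracket of any two of the fields $Jy,Iy,Ky$ is a multiple of the third, so
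$$dT(Jy,Iy,Ky)=Jy\big(T(Iy,Ky)\big)-Iy\big(T(Jy,Ky)\big)+Ky\big(T(Jy,Iy)\big).$$
We multiply by $\kappa\,g(y,Ly)/(2\rho^2)$ and integrate by parts:
$$\int\kappa\,\Big(\rho^{-2}g(Jy,Ly)\,T(Iy,Ky)-T(Jy,\pi JLy)\Big)dm=O(\cM),$$
where $\pi$ is the orthogonal projection onto the span of $Iy$ and $Ky$. Up to errors $O(|T(y,Jy)|+\rho^3\ell)$, we can replace $T(Iy,Ky)$ by $\rho^2\ell$, and $T(Jy,\pi JLy)$ by $T(y,Ly)$. So \eqref{c1} and \eqref{abs} give $\int\kappa\,g(y,JLy)\ell\,dm=O(\cM)$. The map $L\mapsto JL$ is a bijection of the symmetric antilinear maps, and the symmetric part of an antilinear map is antilinear. This proves \eqref{c2}, and completes the proofs of Proposition \ref{prop} and Theorem \ref{holder}.

\section{Proof of Theorem \ref{blow}}
In this section uniform constants may depend on $C^k$ bounds for $F$. Thus $\sigma$ is comparable to $dV$, and $\lambda\geq2e^{F/2}\geq C^{-1}$. We use two results of \cite{TWY}. The first is that an upper bound for $\lambda$ implies bounds for all derivatives of $\ti\omega$. The second is the inequality $\Delta_{\ti g}\log\lambda\geq-C\,\tr{\ti g}{g}-C$ from \cite[Lemma 3.2]{TWY}, which here gives
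\begin{equation}\label{twy}
\Delta_{\ti g}\log\lambda\geq-C\lambda.
\end{equation}
Let $u,b$ be as in \eqref{dec}. The main step is the following.

\begin{proposition}\label{cur}
There is a smooth function $v>0$ with $\int_Mv\sigma=1$ such that, if we put
$$\Lambda=\int_Mv\,d\mu,\qquad S=\Lambda^{-1}v\,\ti\omega,\qquad d\tau=\omega\wedge S,$$
then $\sup_M\lambda$ is bounded in terms of $\Lambda$ and uniform constants, and
\begin{gather}
|dS|_g\leq\vartheta\,\tr gS\quad\text{for a function $\vartheta$ with}\quad\int_M\vartheta^2d\tau\leq C,\label{s1}\\
\Big|1+\int_MS\wedge db\Big|\leq C\Lambda^{-1},\label{s2}\\
\Big|\int_MS\wedge d\eta\Big|\leq C\|d\eta\|_{L^2(g)}\quad\text{for all Lipschitz $1$-forms }\eta.\label{s3}
\end{gather}
\end{proposition}

\noindent {\bf Proof of Theorem \ref{blow} assuming Proposition \ref{cur}.}
Suppose that $\sup_M\lambda_j\to\infty$ along a subsequence, so that $\Lambda_j\to\infty$. By \eqref{dec} we may assume that $b_j$ converges uniformly. Each $\tau_j$ is a probability measure, so $dS_j$ is bounded in $L^1$ by \eqref{s1}. Fix a smooth $1$-form $\eta$ which is uniformly close to $\lim b_j$. Then \eqref{s2} gives $|\int_MS_j\wedge d\eta|\geq\frac12$ for large $j$.

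Let $t\geq e$, and let $0\leq\chi\leq1$ be Lipschitz and equal to $1$ on $\{\lambda_j\geq t\}$. We have $\tau_j\{\lambda_j<t\}\leq Ct/\Lambda_j$. So \eqref{s1} and the Cauchy-Schwarz inequality give
$$\Big|\int_MS_j\wedge d((1-\chi)\eta)\Big|\leq C\sqrt{t/\Lambda_j}.$$
Applying \eqref{s3} to $\chi\eta$, we conclude that
\begin{equation}\label{key}
\tfrac12\leq C\|\chi\|_{W^{1,2}(g)}+C\sqrt{t/\Lambda_j},
\end{equation}
where $C$ depends on $\eta$ but not on $j,t,\chi$.

In case (a), choose $\chi$ equal to $1$ on an open neighborhood of $Z$, with $C\|\chi\|_{W^{1,2}}\leq\frac14$. By compactness there is $t$ such that $\lambda_j<t$ outside this neighborhood for all $j$. Letting $j\to\infty$ in \eqref{key} gives a contradiction.

In case (b), take $\chi=\min(1,\log^+\lambda_j/\log t)$. We multiply \eqref{twy} by $\min(\lambda_j,t)$, integrate by parts, and use \eqref{alg} and (b):
\[\begin{split}
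\int_{\{\lambda_j<t\}}|d\log\lambda_j|_g^2\,dV&\leq C\int_{\{\lambda_j<t\}}\lambda_j|d\log\lambda_j|^2_{\ti g_j}\sigma_j\\
&\leq C\int_M\lambda_j\min(\lambda_j,t)\,dV\leq C\log t.
\end{split}\]
Also $\int_M(\log^+\lambda_j)^2dV\leq C$. Hence $\|\chi\|^2_{W^{1,2}}\leq C/\log t$. Fixing $t$ large and letting $j\to\infty$ again contradicts \eqref{key}.\\

\noindent {\bf Proof of Proposition \ref{cur}, except for \eqref{s3}.}
Let $s=\lambda^5/\int_M\lambda^5\sigma$, and let $v$ solve
$$v-\Delta_{\ti g}v=s.$$
Then $v>0$, $\int_Mv\sigma=1$ and $\Lambda\geq C^{-1}$. By \eqref{twy},
$$\int_Ms\log s\,\sigma+\log\int_M\lambda^5\sigma=5\int_Ms\log\lambda\,\sigma=5\int_Mv(\log\lambda-\Delta_{\ti g}\log\lambda)\sigma\leq C\Lambda.$$
Both terms on the left are bounded below, so each is at most $C\Lambda$. For $q\geq4$, multiplying \eqref{twy} by $\lambda^q$ and using \eqref{sob} gives
$$\|\lambda^q\|_{L^{4/3}}\leq Cq\int_M\lambda^{q+1}\sigma\leq Cq\,\|\lambda\|_{L^5}\|\lambda^q\|_{L^{5/4}}.$$
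Since $\frac43>\frac54$, Moser iteration bounds $\sup_M\lambda$ in terms of $\|\lambda\|_{L^5}$, and hence in terms of $\Lambda$.

By Jensen's inequality, every probability density $s'$ and every function $\psi$ satisfy
\begin{equation}\label{ent}
\int_M\psi s'\sigma\leq\int_Ms'\log s'\,\sigma+\log\int_Me^\psi\sigma.
\end{equation}
Taking $s'=s$ and $\psi=\log v$ gives
\begin{equation}\label{fisher}
\int_Mv\log v\,\sigma+\frac12\int_M\frac{|dv|^2_{\ti g}}v\sigma=\int_Ms\log v\,\sigma\leq C\Lambda,
\end{equation}
and again each term on the left is at most $C\Lambda$. By \eqref{alg} we have $|dv\wedge\ti\omega|_g\leq C\sqrt\lambda\,|dv|_{\ti g}$. So \eqref{s1} holds with $\vartheta=C|dv|_{\ti g}/(v\sqrt\lambda)$.

For every smooth $\psi$ we have
\begin{equation}\label{ddc}
\int_MS\wedge dd^c\psi=\frac1{2\Lambda}\int_M\psi(v-s)\sigma.
\end{equation}
For $\psi=u$ this is $O(\Lambda^{-1})$. Since $\int_MS\wedge\ti\omega=\Lambda^{-1}$ and $\int_MS\wedge\omega=1$, wedging \eqref{dec} with $S$ gives \eqref{s2}.\\

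\noindent {\bf Proof of \eqref{s3}.}
Combining \eqref{ddc} with \eqref{ent}, for $s'=s$ and $s'=v$, we see that
\begin{equation}\label{almost}
\Big|\int_MS\wedge dd^c\psi\Big|\leq C\quad\text{whenever}\quad\int_Me^{c|\psi|}dV\leq C'
\end{equation}
with $c,C'>0$ uniform. This applies to the functions $G$ in \eqref{G}, and gives
\begin{equation}\label{tau}
\tau(B_r(x))\leq Cr^2,\qquad\int_M\delta(x,z)^{-1}d\tau(z)\leq C.
\end{equation}

We will subtract from $S$ an exact form which has nearly the same self-dual part. From now on all operators refer to $g$. Let $\Delta_g\psi=2\,\omega^{(1,1)}\wedge dd^c\psi/dV$, and let $\Delta_H=dd^*+d^*d$. Define functions $f,h$ by
$$\Delta_gf-f=\tr gS,\qquad\Delta_Hh+h=f.$$
The standard bound for the Green's function gives $|f(x)|\leq C\int_M\delta^{-2}d\tau$. By \eqref{tau}, the proof of \eqref{hed} applies to $\tau$, so $\int_Me^{c|f|}dV\leq C$. In particular
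\begin{equation}\label{fh}
\Big|\int_MS\wedge dd^cf\Big|+\|f\|_{L^2}+\|h\|_{W^{2,2}}\leq C.
\end{equation}

The $(2,0)+(0,2)$-part of $dd^c\psi$ equals $\cN(d\psi)$ for a bundle map $\cN$. In a unitary coframe $\theta^1,\theta^2$, its $(0,2)$-part is a constant multiple of $\psi_iN^i_{\ov j\,\ov k}\,\ov{\theta^j}\wedge\ov{\theta^k}$, where $N$ is the Nijenhuis tensor. Such forms are self-dual, and
$$S^+=\tfrac12(\tr gS)\,\omega^{(1,1)},\qquad(dd^cf)^+=\tfrac12(\Delta_gf)\,\omega^{(1,1)}+\cN(df).$$
Put $\beta=-2d^*\cN(dh)$. On self-dual forms $2(dd^*)^+=\Delta_H$, so
$$(d\beta)^+=-\Delta_H\cN(dh)=-\cN(df)+O(|\nabla^2h|+|\nabla h|).$$
By \eqref{fh}, the form $R=S-dd^cf-d\beta$ satisfies $\|R^+\|_{L^2}\leq C$. On the other hand,
$$\|R^+\|^2_{L^2}-\|R^-\|^2_{L^2}=\int_MR\wedge R=\int_MS\wedge S-2\int_MS\wedge dd^cf-2\int_MS\wedge d\beta.$$
Since $S\wedge S\geq0$, it follows from \eqref{fh} and \eqref{s1} that
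\begin{equation}\label{R}
\|R\|^2_{L^2}\leq C+C\int_M|\beta|_g\,\vartheta\,d\tau.
\end{equation}

It remains to estimate $\beta$. The leading part of $\beta^{(0,1)}$ is a multiple of $h_{ij}N^i_{\ov j\,\ov k}\ov{\theta^k}$, so only the $(2,0)$-part of the Hessian of $h$ occurs:
$$|\beta|_g\leq C\sum_{i,j}|h_{ij}|+C|\nabla h|.$$
We have $h(x)=\int_M\Gamma(x,z)\,d\tau(z)$, where $\Gamma$ is a multiple of the Green's function of $(\Delta_g-1)(\Delta_H+1)$. The principal symbol of this operator is a constant multiple of $|\xi|_g^4$. So near the diagonal $\Gamma=c_0\log\delta+\Gamma'$, where $c_0$ is a constant and $\Gamma'$ is the kernel of an operator of order $-5$. In particular $|\nabla_x\Gamma'|+|\nabla_x^2\Gamma'|\leq C\delta^{-1}$.

For $z=E(y)$, the Hessian of $\log\delta(\cdot,z)$ at $x$ is $\rho^{-2}g-2\rho^{-4}y\otimes y+O(\rho^{-1})$. The first term has no $(2,0)$-part. The real and imaginary parts of the $(2,0)$-components of the second have the form $\rho^{-4}g(y,Ly)$ with $L$ antilinear. We can therefore apply \eqref{c2} with $\kappa=\zeta$. Using \eqref{tau} and \eqref{s1} to bound $\cM$ and the remainder terms, we obtain
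$$|\beta|_g(x)\leq C+C\int_M\frac{\vartheta(z)}{\delta(x,z)}d\tau(z).$$
Since $2\vartheta(x)\vartheta(z)\leq\vartheta(x)^2+\vartheta(z)^2$, another application of \eqref{tau} gives
$$\int_M|\beta|_g\,\vartheta\,d\tau\leq C+C\int_M\vartheta^2d\tau\leq C.$$
So $\|R\|_{L^2}\leq C$ by \eqref{R}. As $\int_MS\wedge d\eta=\int_MR\wedge d\eta$, this proves \eqref{s3}, and completes the proofs of Proposition \ref{cur} and Theorem \ref{blow}.

\section{Proof of Theorem \ref{ex}}
\noindent {\bf The local solutions.}
Let $Y$ be the mapping torus of a hyperbolic element of $SL(2,\mathbb{Z})$ with positive eigenvalues. Let $x_1,x_2$ be linear coordinates along the eigendirections. For a suitably scaled coordinate $s$ on the base, the forms $\theta^2=e^sdx_1$, $\theta^3=e^{-s}dx_2$ and $\theta^4=ds$ descend to a real coframe on $Y$. Writing $\theta^{ij}=\theta^i\wedge\theta^j$ and so on, we have
$$d\theta^2=-\theta^{24},\qquad d\theta^3=\theta^{34},\qquad d\theta^4=0.$$
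On $\mathbb{R}\times Y$, with coordinate $t$ on $\mathbb{R}$, put $\theta^1=dt+mt\,\theta^4$. Define $J$ by declaring $\theta^1+\sqrt{-1}\theta^2$ and $\theta^3+\sqrt{-1}\theta^4$ to be of type $(1,0)$.

Given a function $P(t)$, let $p=P'$ and $q=mtP'-(m+1)P$, so that
\begin{equation}\label{ode}
q'=mtp'-p.
\end{equation}
Conversely, every solution of \eqref{ode} arises from $P=(mtp-q)/(m+1)$. Put $\Omega[P]=d(p\theta^2+q\theta^3)$. Using \eqref{ode} we find
$$\Omega[P]=p'\theta^{12}+(q+mtq')\theta^{34}+q'(\theta^{13}+\theta^{24}),\qquad\Omega[P]^2=2(pq)'\theta^{1234}.$$
So $\Omega[P]$ is an exact $(1,1)$-form, and it is positive where $p'>0$ and $(pq)'>0$.

Define $p_\ve(t)$ and $q_\ve(t)$ by
\begin{equation}\label{sol}
t=p_\ve(p_\ve^2+\ve)^{\frac{m-1}2},\qquad q_\ve=\ve(p_\ve^2+\ve)^{\frac{m-1}2}.
\end{equation}
Regarding $t$ and $q$ as functions of $p$, we have $\frac{dt}{dp}=(p^2+\ve)^{\frac{m-3}2}(mp^2+\ve)>0$ and
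$$mt-p\frac{dt}{dp}=(m-1)\ve p(p^2+\ve)^{\frac{m-3}2}=\frac{dq}{dp},$$
which is \eqref{ode}. Let $P_\ve$ be the corresponding function. Since $p_\ve q_\ve=\ve t$, the form $\Omega[P_\ve]$ is positive for $\ve>0$, and
$$\Omega[P_\ve]^2=2\ve\,\theta^{1234}.$$
Moreover $P_\ve(t)$ is smooth in $(t,\ve)\in\mathbb{R}\times[0,1]$ away from $(0,0)$, and
\begin{equation}\label{pp}
p_\ve'(0)=\ve^{-\frac{m-1}2},\qquad p_0'(t)=\tfrac1m|t|^{\frac1m-1},\qquad q_0=0.
\end{equation}

\noindent {\bf Closing up.}
Let $Q$ be a smooth even function which vanishes on $[-1,1]$ and has $Q'''>0$ on $(1,\infty)$. For $t>1$ the associated $p,q$ satisfy $0<p\leq(t-1)p'$, and hence $q'>0$ and $q>0$. By parity, $\Omega[Q]$ is positive on $\{|t|>1\}$. Let $\zeta(t)$ be a cutoff equal to $1$ on $[-2,2]$ and supported in $(-3,3)$, and set
$$\ti\omega_\ve=\Omega[\zeta P_\ve]+A\,\Omega[Q]\quad\text{on }[-4,4]\times Y.$$
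On $\{|t|\leq2\}$ we have $\ti\omega_\ve\geq\Omega[P_\ve]$. For a large constant $A$, the forms $\ti\omega_\ve$ are positive on $\{2\leq|t|\leq4\}$, uniformly in $\ve\in[0,1]$.

On $\{|t|\geq3\}$ the form $\ti\omega_\ve$ does not depend on $\ve$. It has the primitive $\eta=A(p\theta^2+q\theta^3)$, with $p,q$ associated to $Q$, and $\eta\wedge d\eta=2A^2pq\,\theta^{234}$ on each slice. Since $pq$ has the sign of $t$, both boundary components are convex of contact type. By Etnyre-Honda \cite{EH}, every closed cooriented contact $3$-manifold has a concave symplectic filling. We glue one such filling to each boundary component, independently of $\ve$, and obtain a closed manifold $M$. We extend $J$ over the two fillings as a compatible almost-complex structure, and put $\omega=\ti\omega_1$.

The difference $\ti\omega_\ve-\omega$ is the differential of a $1$-form supported in $\{|t|<3\}$, so $[\ti\omega_\ve]=[\omega]$. Part (a) holds because $\ti\omega_\ve^2=2\ve\theta^{1234}$ on $\{|t|\leq1\}$, while $\ti\omega_\ve$ converges smoothly away from $Y=\{t=0\}$. On $\{|t|\leq1\}$ we have $\lambda_\ve\geq C^{-1}p_\ve'$, so (b) follows from \eqref{pp} and Fatou's lemma.\\

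\noindent {\bf Proof of (c).}
Suppose that $\sup_M|\vp_\ve|\leq B$ along a sequence $\ve\to0$. Let $\psi(t)\geq0$ be smooth with compact support in $(0,1)$. By the definition of $\vp_\ve$,
$$\int_M\psi\,(\omega\wedge\ti\omega_\ve-\ti\omega_\ve^2)=-\int_M\vp_\ve\,dd^c\psi\wedge\ti\omega_\ve.$$
On the support of $\psi$ the forms $\ti\omega_\ve$ converge to $\ti\omega_0=p'\theta^{12}$, where $p=t^{1/m}$. Hence
\begin{equation}\label{lim}
\int_M\psi\,\omega\wedge\ti\omega_0\leq B\int_M|dd^c\psi\wedge\ti\omega_0|.
\end{equation}
The distribution $\theta^1=\theta^2=0$ is integrable and $J$-invariant. Put $D=mt\partial_t=p\partial_p$. On the leaves we have $d\psi=-D\psi\,\theta^4$ and $d^c\psi=\frac12D\psi\,\theta^3$, and so
$$dd^c\psi\wedge\ti\omega_0=\tfrac12(D^2\psi+D\psi)\,dp\wedge\theta^{234}.$$
Take $\psi=\chi(\log p)/p$, for which $D^2\psi+D\psi=(\chi''-\chi')/p$. Then \eqref{lim} gives
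$$\int_{\mathbb{R}}\chi\leq CB\int_{\mathbb{R}}(|\chi'|+|\chi''|)$$
for all smooth $\chi\geq0$ with compact support in $(-\infty,0)$. This fails for a cutoff which equals $1$ on a long interval. This contradiction proves (c) and completes the proof of Theorem \ref{ex}.

\end{document}
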